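\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\Q}{\mathcal Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\title{The Markov property for $\varphi^4_3$ on arbitrary domains\\ and in infinite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the $\varphi^4_3$ model satisfies Nelson's Markov property with respect to every open set. The result holds for all values of the coupling constant, mass and external field, on tori and in the pure phases on infinite cylinders and on $\mathbb R^3$. The boundary may be unbounded and arbitrarily rough, and we condition only on the field on the boundary itself. For infinite volume limits that are not pure, we prove the same for bounded domains. This extends the Markov property for flat cuts of compact cylinders and tori due to Barashkov and Gunaratnam (2025). As a consequence, the time-zero fields are cyclic and the infinite volume Hamiltonian generates a Markov semigroup. The main step is to show that conditioning commutes with the continuum limit. We use correlation inequalities, in particular that of Ding, Song and Sun, together with noisy observations of the field.
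\end{abstract}

\tableofcontents

\section{Introduction}

Euclidean field theory describes relativistic quantum fields through probability measures on distributions. In Nelson's formulation \cite{N73a}, the passage back to Minkowski space rests on the \emph{Markov property}: given the field on the boundary of an open set, the fields inside and outside are independent. For half-spaces, this identifies the physical Hilbert space with an $L^2$ space of time-zero fields, and the Hamiltonian with the generator of a Markov process. Lattice approximations have this property trivially, but conditional independence is not preserved by weak limits. Most constructions therefore use the weaker property of reflection positivity \cite{OS73}.

The Markov property holds for the free field \cite{N73b} and, on bounded domains, for $P(\varphi)_2$ models \cite{Ne73,GRS75}. For unbounded domains it is called the \emph{global} Markov property, and it is much harder. In two dimensions it has been proved for weak trigonometric interactions \cite{AHK79} and for weakly coupled $\varphi^4_2$ \cite{AHKZ89}. On the lattice it holds for the plus state of a ferromagnet \cite{F80,G80}, but it can fail for extremal Gibbs states of other interactions \cite{K85}.

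We are concerned with the $\varphi^4_3$ model, constructed in \cite{GJ73,FO76,BFS83b,GH21} among other works. Its restriction to a plane is singular with respect to the free field \cite{AL08}. Barashkov and Gunaratnam \cite{BG25} overcame this obstacle for flat cuts $\{t\}\times\mathbb T^2$ of compact cylinders and tori. They constructed the interacting boundary law, proved a gluing formula, and deduced the first Markov property for the model \cite[Theorem 1.4]{BG25}. They asked whether it extends to general domains, to infinite volume, and to unbounded boundaries \cite[Section 1.5(ii)]{BG25}. We know of no later result on these questions.

In this article we answer all three. We work with limits of periodic lattice measures, and we never construct the boundary law. In particular we do not obtain the amplitudes of \cite{BG25}. The precise statements follow.

\subsection{Boundary conditions on arbitrary closed sets}

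Fix $\lambda>0$ and $r\in\R$. For $\eps\in\{2^{-1},2^{-2},\dots\}$ and $L_1,L_2,L_3\in\{1\}\cup2\mathbb N$, let $\Lambda=\prod_i(\eps\Z/L_i\Z)$. We write $\int$ for $\eps^3\sum_{x\in\Lambda}$ and $\Delta$ for the lattice Laplacian. The lattice model with external field $h\in\R$ is
\begin{equation}\label{eq:model}
\nu_h(d\ph)\propto\exp\Big(-\int\Big[\tfrac12\ph(-\Delta\ph)+\tfrac\lambda4\ph^4+\tfrac12(r+a_\eps)\ph^2-h\ph\Big]\Big)\,d\ph .
\end{equation}
Here $a_\eps=-3\lambda G(0)+6\lambda^2\int G^3$ is the usual counterterm, where $G$ is the kernel of $(1-\Delta)^{-1}$ on $\eps\Z^3$. Let $m(h)=\E_{\nu_h}[\ph_0]$. We regard a lattice field as a periodic function that is constant on the cells $x+[0,\eps)^3$.

Consider a sequence $(\Lambda_n,h_n)$ such that $\eps_n\to0$, $h_n\to h$, and each side length is either constant or tends to infinity. Let $M$ be the limiting product of circles and lines. Thus $M$ may be a torus, the cylinder $\R\times\mathbb T^2$, or $\R^3$. Let $\ph_n$ have law $\nu_{h_n}$ on $\Lambda_n$, and let $m_n$ be the function $m$ on $\Lambda_n$.

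\begin{definition}
If $\ph_n$ converges in law in $H^{-2}_{\rm loc}(M)$, its limit law $\nu$ is a \emph{$\varphi^4_3$ measure on $M$}. The sequence and its limit are \emph{pure} if, possibly after the flip $\ph\mapsto-\ph$, we have $h_n\geq0$ and
\begin{equation}\label{eq:pure}
\lim_{\delta\downarrow0}\limsup_{n\to\infty}\big[m_n(h_n+\delta)-m_n(h_n)\big]=0 .
\end{equation}
\end{definition}

\begin{proposition}\label{prop:exist}
The sequence $(\ph_n)$ is always tight, and a pure $\varphi^4_3$ measure exists for every $(\lambda,r,h)$ and every $M$. Every $\varphi^4_3$ measure is pure if $h\neq0$, or if $M$ is compact, or if the zero field susceptibilities $m_n'(0)$ are bounded.
\end{proposition}

At $h=0$, the plus and minus phases are obtained by letting $h_n\to0$ slowly, and they are pure.

Under a $\varphi^4_3$ measure, $\ph(\xi)$ is a well-defined random variable for each compactly supported $\xi\in H^{-1}(M)$; see Section \ref{sec:twopoint}. For $A\subset M$, let $\F(A)$ be the completed $\sigma$-algebra generated by the $\ph(\mu)$, where $\mu\in H^{-1}(M)$ is a positive measure with compact support in $A$. If $A$ is open, this is the usual $\sigma$-algebra generated by test functions in $A$.

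Identify $\Lambda_n$ with a subset of $M$, using a fundamental domain centred at the origin. For closed $K\subset M$, let $N_n(K)$ be the set of sites within distance $2\eps_n$ of $K$. We say that $B_n\subset\Lambda_n$ \emph{approximates} $K$ if $B_n\supset N_n(K)$ and each compact set disjoint from $K$ is disjoint from $B_n$ for large $n$. Our first result identifies the conditional law given $\F(K)$ as the limit of the lattice models with boundary condition $\ph_n|_{B_n}$.

\begin{theorem}\label{thm:conv}
Let $\ph_n\to\ph$ almost surely in $H^{-2}_{\rm loc}(M)$, in any coupling. Let $B_n$ approximate a closed set $K$. Assume that $\bigcup_nB_n$ is bounded or that the sequence is pure. Then, for every bounded continuous $F$,
\[
\E\big[F(\ph_n)\,\big|\,\ph_n|_{B_n}\big]\longrightarrow\E\big[F(\ph)\,\big|\,\F(K)\big]\qquad\text{in }L^2 .
\]
\end{theorem}

\subsection{The Markov property}

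We now state our main result.

\begin{theorem}\label{thm:markov}
Let $\lambda>0$ and $r,h\in\R$, and let $\nu$ be a pure $\varphi^4_3$ measure on $M$.
\begin{enumerate}
\item[(i)] If closed sets $K_j$ decrease to $K$, then $\bigcap_j\F(K_j)=\F(K)$.
\item[(ii)] If $K_1,K_2$ are closed and $K_1\cup K_2=M$, then $\F(K_1)$ and $\F(K_2)$ are conditionally independent given $\F(K_1\cap K_2)$. In particular, for every open $O\subset M$ and every bounded $\F(\overline O)$-measurable $F$,
\[
\E_\nu[F\mid\F(O^c)]=\E_\nu[F\mid\F(\partial O)] .
\]
\end{enumerate}
For an arbitrary $\varphi^4_3$ measure, (i) holds if the $K_j$ are compact, and (ii) holds if $K_1$ or $K_2$ is compact.
\end{theorem}

Nelson's $\sigma$-algebra of a closed set $K$ uses all $\xi\in H^{-1}$ supported in $K$. For compact $K$ it lies between $\F(K)$ and the germ $\sigma$-algebra of $K$, so all three coincide by (i). It therefore equals $\F(K)$ for every closed $K$, and (ii) is exactly Nelson's Markov property. Taking $K=\emptyset$ in (i) shows that pure measures are tail trivial.

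Peroni and Weber \cite{PW26} recently proved that, for $h=0$ and $r$ above the threshold for bounded susceptibility, the lattice measures converge to a Euclidean invariant measure on $\R^3$. By Theorem \ref{thm:markov}, that measure is a Euclidean Markov field in the sense of \cite{N73a}.

\subsection{The $\varphi^4_3$ Hamiltonian in infinite volume}

Let $M=\R\times\Sigma$. Write $T_t$ for translation by $t$ in the first coordinate, $\theta$ for reflection in $\{0\}\times\Sigma$, and $\E_0$ for conditional expectation given $\F(\{0\}\times\Sigma)$. Let $\mathcal H=L^2(\F(\{0\}\times\Sigma),\nu)$. For $\Sigma=\mathbb T^2$, a Hamiltonian on an $L^2$ space of boundary fields was constructed in \cite[Theorem 1.5]{BG25}. The next result includes $\Sigma=\R^2$.

\begin{theorem}\label{thm:ham}
Let $\nu$ be a pure $\varphi^4_3$ measure on $\R\times\Sigma$. Then $\mathbf P_t=\E_0T_t$, $t\geq0$, is a strongly continuous, self-adjoint Markov semigroup on $\mathcal H$. Writing $\mathbf P_t=e^{-t\mathbf H}$, the kernel of $\mathbf H$ consists of the constants. Moreover $\E[(\theta F)F']=\langle\E_0F,\E_0F'\rangle_{\mathcal H}$ for all real $F,F'\in L^2(\F(\R_+\times\Sigma))$. Thus $\mathcal H$ is the Osterwalder--Schrader Hilbert space, and the time-zero fields are cyclic.
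\end{theorem}

\subsection{Strategy of proof of Theorem \ref{thm:conv}}

We must show that no information about $F$ is hidden in the lattice-scale details of $\ph_n|_{B_n}$. There are three parts.

\emph{Part I: Harmonic measure.} By the Ding--Song--Sun inequality \cite{DSS23}, the gradient of $\E[F\mid\ph|_B]$ in the boundary condition is dominated by a deterministic function $\omega_B$, an interacting harmonic measure. We prove that $\omega_B$ has bounded Newtonian potential, uniformly in the lattice and in $B$. It follows that a limit $\mu$ of the $\omega_{B_n}$ is supported on $K$ and belongs to $H^{-1}$.

\emph{Part II: Noisy observations.} We observe the field along $\mu$ through Gaussian noise. Enough such observations determine $\E[F\mid\ph_n|_{B_n}]$ up to a small error. A single weak observation is uniformly log-concave given the earlier ones, and this lets us replace it by finitely many averages. These averages pass to the limit.

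\emph{Part III: Infinite volume.} A small positive field makes the susceptibility finite, and distant boundary conditions then have little effect. Condition \eqref{eq:pure} lets us remove the field.

Noisy observation is a form of Eldan's stochastic localization \cite{E13}. Bauerschmidt and Dagallier \cite{BD24} combined the equivalent Polchinski flow with \cite{DSS23} and the skeleton inequalities \cite{BFS83a,BFS83b} to prove log-Sobolev inequalities for $\varphi^4_3$, and we borrow this combination. The use of stochastic monotonicity for the global Markov property goes back to \cite{F80,G80,AHKZ89}.

\subsection{Open problems}

\begin{enumerate}
\item[(i)] \textbf{Mixed phases.} At $h_n=0$ in the ordered phase, we do not prove Theorem \ref{thm:markov}(ii) when $K_1$ and $K_2$ are both unbounded. This limit should be the even mixture of the plus and minus phases, but we have no proof of that in the continuum.
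\item[(ii)] \textbf{Segal's axioms.} We identify conditional laws but not their normalizations. A gluing formula in general geometries remains open.
\end{enumerate}

\subsection{Paper organization}

Section \ref{sec:prelim} collects correlation inequalities and bounds on the two-point function. Section \ref{sec:main} states two technical theorems and deduces Theorems \ref{thm:conv} and \ref{thm:markov} from them. The technical theorems are proved in Sections \ref{sec:harm} and \ref{sec:noisy}, and Theorem \ref{thm:ham} in Section \ref{sec:ham}. The appendices prove the bounds on the two-point function.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Constants $c,C$ may depend on $\lambda$, $r$, a bound on $|h|$, and the observable $F$. They do not depend on $\Lambda$, or on the sets $B$ and potentials $V,W$ below. We always take $\eps$ small, depending on $\lambda$ and $r$.

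Kernels act by $\int$, so the identity $I$ has kernel $\delta=\eps^{-3}\one_{x=y}$. Inequalities between kernels are pointwise. A function written between two kernels acts by multiplication. We set $\ph(f)=\int\ph f$ and $|x|_\eps=|x|\vee\eps$, where $|x|$ is the distance to $0$ on the torus.

Let $G_s=(s-\Delta)^{-1}$ on $\Lambda$. For $1\le s\le\eps^{-2}$ we have the standard bounds
\begin{equation}\label{eq:green}
\frac{c\,e^{-C\sqrt s|x|}}{|x|_\eps}\le G_s(x)\le\frac{Ce^{-c\sqrt s|x|}}{|x|_\eps},\qquad|\nabla G_s(x)|\le\frac{Ce^{-c\sqrt s|x|}}{|x|_\eps^2}.
\end{equation}
For $\omega\geq0$, define $\|\omega\|_*=\sup_z\int_{|x-z|\le1}\omega(x)|x-z|_\eps^{-1}dx$.

Let $\partial_x=\eps^{-3}\partial/\partial\ph_x$. We write $F\preceq f$ if $0\le\partial_xF\le f(x)$ for all $x$ and $\ph$. Let $\mathcal C$ be the class of observables $F=\Phi(\ph(f_1),\dots,\ph(f_k))$, where $0\le f_i\in C_c^\infty(M)$ and $\Phi$ is smooth and bounded, with bounded non-negative first derivatives. On the lattice, each $F\in\mathcal C$ satisfies $F\preceq f$ for some $f$ whose supremum and support are bounded uniformly in $\Lambda$. For open $O$, the elements of $\mathcal C$ with all $f_i$ supported in $O$ span a dense subspace of $L^2(\F(O))$.

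\subsection{Correlation inequalities}

For $V:\Lambda\to[0,\infty)$ and $g:\Lambda\to\R$, let $\nu_{V,g}$ be the measure \eqref{eq:model} with $r+V(x)$ and $g(x)$ in place of $r$ and $h$. Write $\langle\cdot\rangle_V$ for expectation under $\nu_{V,0}$, and $S_V(x,y)=\langle\ph_x\ph_y\rangle_V$. For constant $V=s$ we write $S_s(x)=S_s(0,x)$. For $B\subset\Lambda$, let $S^B=\lim_{T\to\infty}S_{T\one_B}$ be the two-point function with zero boundary condition on $B$. Integration by parts gives
\begin{equation}\label{eq:ibp}
(-\Delta+r+a_\eps+V)S_V(x,y)+\lambda\langle\ph_x^3\ph_y\rangle_V=\delta(x-y).
\end{equation}

We use the following known results. The first three hold for any finite $\varphi^4$ ferromagnet, so they also apply after conditioning on $\ph|_B$.

\begin{enumerate}
\item[(C1)] \emph{FKG} \cite{GRS75}. Increasing functions are positively correlated under $\nu_{V,g}$, and $\nu_{V,g}$ is stochastically increasing in $g$. Hence, as in \cite{Ne80}, if $F\preceq f$ and $F'$ is increasing, then $0\le\Cov(F,F')\le\Cov(\ph(f),F')$.
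\item[(C2)] \emph{Ding--Song--Sun} \cite{DSS23}, \cite[Section 2]{BD24}. For every $g$, we have $\Cov_{\nu_{V,g}}(\ph_x,\ph_y)\le S_V(x,y)$. Under $\nu_h$ conditioned on $\ph|_B$, the bound is $S^B(x,y)$.
\item[(C3)] \emph{Griffiths and GHS} \cite{SG73}. The moments of $\nu_{V,0}$ are non-negative and decreasing in $V$. The function $m$ is concave on $[0,\infty)$.
\item[(C4)] \emph{Infrared and chessboard bounds} \cite{FSS76,FILS78}. Let $p(h)$ be the logarithm of the partition function of \eqref{eq:model} divided by $L_1L_2L_3$. Then
\[
\E_{\nu_h}[\ph(\Delta\xi)^2]\le\int\xi(-\Delta\xi),\qquad\E_{\nu_h}\big[e^{t\ph(\one_{[0,1)^3})}\big]\le e^{p(h+t)-p(h)} .
\]
\item[(C5)] \emph{Skeleton inequalities} \cite{BFS83a,BFS83b}. We have
\[
\lambda\langle\ph_x^3\ph_y\rangle_V=3\lambda S_V(x,x)S_V(x,y)-6\lambda^2\int S_V(x,z)^3S_V(z,y)\,dz+\mathcal R_V(x,y),
\]
with $\mathcal R_V\geq0$. This is the tree bound for a general ferromagnet; $V$ only changes the diagonal of the quadratic form. For constant $V=s$, also $\mathcal R_s\le54\lambda^3\big(S_s\cdot(S_s^2*S_s^2)\big)*S_s$.
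\item[(C6)] \emph{Ultraviolet stability} \cite{GH21}; see also \cite[Section 1]{BD24}. On the unit torus, $\sup_\eps\int S_0<\infty$.
\end{enumerate}

\subsection{Noisy observations}\label{sec:obs}

Let $\ph\sim\nu_{V,g}$, let $W\geq0$, and let $\beta$ be an independent white noise on $\Lambda$. We call $Z=W\ph+\sqrt W\beta$ an \emph{observation of strength $W$}. By Bayes' formula, the law of $\ph$ given $Z$ is $\nu_{V+W,g+Z}$. This yields an inequality of Simon--Lieb type \cite{S80,L80} that holds in any external field.

\begin{lemma}\label{lem:SL}
Let $F\preceq f$ and $u(x)=\Cov_{\nu_{V,g}}(F,\ph_x)$. Then $0\le u\le S_Vf$, and $u\le S_{V+W}(f+Wu)$ for every $W\geq0$. In particular,
\begin{equation}\label{eq:SL}
S_V\le S_{V+W}+S_{V+W}WS_V .
\end{equation}
\end{lemma}

\begin{proof}
The first claim follows from (C1) and (C2). For the second, write
\[
u(x)=\E[\Cov(F,\ph_x\mid Z)]+\Cov(F,\E[\ph_x\mid Z]).
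\]
The first term is at most $S_{V+W}f(x)$. For fixed $\beta$, as a function of $\ph$, we have $\E[\ph_x\mid Z]\preceq S_{V+W}(x,\cdot)W$ by (C1) and (C2). So (C1) bounds the second term by $S_{V+W}(Wu)(x)$. Taking $F=\ph_y$ and $g=0$ gives \eqref{eq:SL}.
\end{proof}

\subsection{The two-point function and the continuum limit}\label{sec:twopoint}

The next two propositions are variants of known bounds \cite{BFS83b,BD24,GH21}. We prove them in Appendices \ref{app:mass} and \ref{app:apriori}.

\begin{proposition}\label{prop:mass}
There exist $s_0\geq1$ and $\gamma>0$ such that $|S_s(x)-G_s(x)|\le Ce^{-\gamma\sqrt s|x|}$ for all $s_0\le s\le\eps^{-2}$.
\end{proposition}

\begin{proposition}\label{prop:apriori}
We have $S_0\le G_1+C$ and $|m(h)|\le C$. If $\xi$ is supported in a ball of radius $R$, then $\E_{\nu_h}[\ph(\xi)^2]\le C_R\int\xi\,G_1\xi$.
\end{proposition}

We record two consequences. First, let $F\in\mathcal C$ and let $u$ be as in Lemma \ref{lem:SL}. For $s_0\le s\le\eps^{-2}$, put $u^s=sG_su$. Then, uniformly in $V$ and $g$,
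\begin{equation}\label{eq:subharm}
0\le u,u^s\le C,\qquad u\le u^s+Cs^{-1/2},\qquad|\nabla u^s|\le C\sqrt s .
\end{equation}
Indeed, $u\le S_0f\le C$ and $u\le S_s(f+su)$, while $\|S_s\|_1\le C/s$ and $\|S_s-G_s\|_1\le Cs^{-3/2}$. The gradient bound follows from \eqref{eq:green}.

Second, let $\xi$ be a compactly supported signed measure on $M$ such that $|\xi|$ has finite energy, that is, $\iint|x-y|^{-1}d|\xi|\,d|\xi|<\infty$. Let $\xi_n(x)=\eps_n^{-3}\xi(x+[0,\eps_n)^3)$, so that $\ph_n(\xi)=\int\ph_n\xi_n$. By \eqref{eq:green} and dominated convergence, $\int\xi_nG_1\xi_n\to\|\xi\|_{H^{-1}}^2$. For smooth $\xi$, Proposition \ref{prop:apriori} then gives $\E[\ph(\xi)^2]\le C_R\|\xi\|^2_{H^{-1}}$ in the limit. This defines $\ph(\xi)$ for all compactly supported $\xi\in H^{-1}$. Now let $\mu$ be a compactly supported positive measure of finite energy. Applying the same bounds to the difference between $\mu$ and a mollification of $\mu$, we find that
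\begin{equation}\label{eq:trace}
\ph_n(\mu)\to\ph(\mu)\quad\text{in probability}
\end{equation}
in any coupling where $\ph_n\to\ph$ almost surely. Similarly, \eqref{eq:green} gives
\begin{equation}\label{eq:energy}
\lim_{s\to\infty}\limsup_{n\to\infty}\int\mu_nG_s\mu_n=0 .
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:exist}]
By Proposition \ref{prop:apriori}, $\E[\ph_n(\xi)^2]\le C_R\|\xi\|_2^2$. Hence $\ph_n$ is bounded in $L^2(\mathbb P;H^{-7/4}_{\rm loc})$, and tightness follows.

After a flip and passage to a subsequence, assume $h_n\geq0$. The increment in \eqref{eq:pure} is at most $\delta m_n(h_n)/h_n$ by (C3), and at most $\delta m_n'(0)$ by (C2). If $M$ is compact, then $m_n'(0)=\int S_0$ is bounded. This proves the last claim, and existence for $h\ne0$.

For $h=0$, pass to a subsequence along which $m_n(1/k)$ converges for every $k\in\mathbb N$. The limits decrease to some $m^*$ as $k\to\infty$. Choose $h_n\downarrow0$ so slowly that $m_n(h_n)\to m^*$. Then \eqref{eq:pure} holds.
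\end{proof}

\section{Conditioning and the Markov property}\label{sec:main}

In this section we state the two technical theorems, and we prove Theorems \ref{thm:conv} and \ref{thm:markov} assuming them. Throughout, $F\in\mathcal C$ and $F\preceq f$.

\subsection{The interacting harmonic measure}

For $B\subset\Lambda$ and $\ph\sim\nu_h$, define
\[
\Psi_B=\E[F\mid\ph|_B],\qquad\Q_B=\E[\Psi_B^2],\qquad\omega_B=\one_B\,(f+\Delta S^Bf).
\]
The quantity $\Q_B$ is increasing in $B$. Since $S^Bf$ is non-negative and vanishes on $B$, we have $\omega_B\geq0$. Also $\omega_B(x)=0$ if $f(x)=0$ and all neighbours of $x$ lie in $B$.

\begin{lemma}\label{lem:lip}
Let $\G$ be generated either by $\ph|_{B'}$ for some $B'\subset B$, or by observations whose strengths are supported in $B$. Then
\[
\Q_B-\E\big[\E[F\mid\G]^2\big]\le\E\int\omega_B(x)\Cov(F,\ph_x\mid\G)\,dx .
\]
\end{lemma}

\begin{proof}
For $x\in B$,
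\[
\partial_x\Psi_B=\E[\partial_xF\mid\ph|_B]+\eps^{-2}\sum_{y\sim x,\ y\notin B}\Cov(F,\ph_y\mid\ph|_B).
\]
By (C1) and (C2), $\Psi_B\preceq\omega_B$. Since $\E[\Psi_B\mid\G]=\E[F\mid\G]$, the left-hand side of the claim equals $\E[\Cov(\Psi_B,F\mid\G)]$. Now apply (C1) to the conditional law given $\G$.
\end{proof}

The first technical theorem is proved in Section \ref{sec:harm}.

\begin{theorem}\label{thm:harm}
We have $\|\omega_B\|_*\le C$, uniformly in $\Lambda$ and $B\subset\Lambda$.
\end{theorem}

\subsection{Observations along a measure}

Work in the coupling of Theorem \ref{thm:conv}, and write $F_n=F(\ph_n)$. Let $\mu$ be a compactly supported positive measure on $M$ with
\begin{equation}\label{eq:bddpot}
\sup_z\int|x-z|^{-1}\mu(dx)<\infty .
\end{equation}
In this subsection, constants may depend on $\mu$. Let $\mathcal H_n\subset L^2(\mu)$ be the finite-dimensional space of functions that are constant on the cells of $\Lambda_n$, and let $\Pi_n$ be the projection onto it. Let $\beta_1,\beta_2,\dots$ be white noises on $L^2(\mu)$, independent of each other and of the fields. For $\tau>0$, define
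\[
y^n_l=\tau\ph_n+\sqrt\tau\,\Pi_n\beta_l\in\mathcal H_n,\qquad\G^n_i=\sigma(y^n_1,\dots,y^n_i).
\]
Each $\mu_ny_l^n$ is an observation of strength $\tau\mu_n$. In the continuum, let $\G_i$ be generated by the variables $\tau\ph(\one_q\mu)+\sqrt\tau\beta_l(\one_q)$, where $l\le i$ and $q$ is a half-open dyadic cube of side at most $1$. The second technical theorem is proved in Section \ref{sec:noisy}.

\begin{theorem}\label{thm:noisy}
There exists $\tau=\tau(\mu)>0$ such that, for all $i$ and all $F\in\mathcal C$, we have $\E[F_n\mid\G_i^n]\to\E[F(\ph)\mid\G_i]$ in $L^2$.
\end{theorem}

We also need to know that conditional covariances are regular along $\mu$. The one-sided bound \eqref{eq:subharm} reduces this to a linear estimate.

\begin{lemma}\label{lem:reg}
Fix $i$ and $\tau$, and let $u(x)=\Cov(F_n,\ph_n(x)\mid\G_i^n)$. Then
\[
\lim_{s\to\infty}\limsup_{n\to\infty}\E\int\mu_n|u-u^s|=0 .
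\]
\end{lemma}

\begin{proof}
By \eqref{eq:subharm}, $|u-u^s|\le u^s-u+Cs^{-1/2}$. Since $sG_s-I=\Delta G_s$, the infrared bound gives
\[
\E\int\mu_n(u^s-u)=\E\big[\Cov(F_n,\ph_n(\Delta G_s\mu_n)\mid\G_i^n)\big]\le\|F\|_\infty\Big(\int\mu_nG_s\mu_n\Big)^{1/2}.
\]
We conclude by \eqref{eq:energy}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:conv}}

By density, and since conditional expectations are contractions, we may assume $F\in\mathcal C$. Let $\Psi_K=\E[F(\ph)\mid\F(K)]$ and $\Q_K=\E[\Psi_K^2]$.

\emph{Step 1: Reduction.} If $\mu$ is supported in $K$, then $\ph_n(\mu)$ is a function of $\ph_n|_{B_n}$ for large $n$. By \eqref{eq:trace}, there are functions $\Theta_n$ of $\ph_n|_{B_n}$ that converge to $\Psi_K$ in $L^2$. Hence
\[
\E[\Psi_{B_n}\Psi_K]=\E[\Psi_{B_n}\Theta_n]+o(1)=\E[F_n\Theta_n]+o(1)\to\Q_K .
\]
Thus $\|\Psi_{B_n}-\Psi_K\|_2^2=\Q_{B_n}-\Q_K+o(1)$, and it suffices to prove
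\begin{equation}\label{eq:goal}
\limsup_n\Q_{B_n}\le\Q_K .
\end{equation}

\emph{Step 2: Bounded sets.} Suppose that $\bigcup_nB_n$ is bounded. Pass to a subsequence realizing the $\limsup$. By Theorem \ref{thm:harm}, along a further subsequence the measures $\eps_n^3\sum_x\omega_{B_n}(x)\delta_x$ converge weakly to a measure $\mu$. This measure is supported in $K$, and it satisfies \eqref{eq:bddpot} by lower semicontinuity.

Consider the observations along this $\mu$, with $\tau$ as in Theorem \ref{thm:noisy}. Note that $\mu_n$ is supported in $B_n$. Let $u$ be as in Lemma \ref{lem:reg}. By Lemma \ref{lem:lip} and \eqref{eq:subharm},
\begin{align*}
\Q_{B_n}-\E\big[\E[F_n\mid\G_i^n]^2\big]&\le\E\int\omega_{B_n}u^s+Cs^{-1/2}\\
&\le\E\int(\omega_{B_n}-\mu_n)u^s+\E\int\mu_n|u^s-u|+\E\int\mu_nu+Cs^{-1/2}.
\end{align*}
For fixed $s$, the functions $u^s$ are uniformly bounded and uniformly Lipschitz, so the first term tends to $0$ as $n\to\infty$. The second is controlled by Lemma \ref{lem:reg}. For the third, the $\G_i^n$-measurable variable $(i\tau)^{-1}\sum_{l\le i}\int y_l^n\,d\mu$ estimates $\ph_n(\mu)$ with mean square error $\mu(M)/(i\tau)$. Therefore
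\[
\E\int\mu_nu=\E[\Cov(F_n,\ph_n(\mu)\mid\G_i^n)]\le\|F\|_\infty\sqrt{\mu(M)/(i\tau)} .
\]
Let $n\to\infty$ and then $s\to\infty$. By Theorem \ref{thm:noisy},
\[
\limsup_n\Q_{B_n}\le\E\big[\E[F(\ph)\mid\G_i]^2\big]+\|F\|_\infty\sqrt{\mu(M)/(i\tau)} .
\]
The $\sigma$-algebra $\G_i$ is contained in the one generated by $\F(K)$ and independent noise. So the first term on the right is at most $\Q_K$. Letting $i\to\infty$ proves \eqref{eq:goal}.

\emph{Step 3: A lattice localization bound.} Let $f$ be supported in $\{|x|<R_0\}$, with $R_0\in\mathbb N$. For $B\subset\Lambda$ and integer $R\geq R_0$, put
\[
B_R^-=B\cap\{|x|<R\},\qquad B_R^+=B\cup\{|x|\geq R\}.
\]
We claim that, for $h\geq0$, $\delta\in(0,1)$ and $R\geq2R_0$,
\begin{equation}\label{eq:local}
\Q_B-\Q_{B_R^-}\le C\big[m(h+\delta)-m(h)\big]+\frac C{\delta R}.
\end{equation}

First work at the field $h+\delta$. Let $v(x)=\Cov(F,\ph_x)$. By (C1) and (C3),
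\[
\int v\le\|f\|_1m'(h+\delta)\le\|f\|_1\,\frac{m(h+\delta)}{h+\delta}\le\frac C\delta .
\]
The function $x\mapsto\E[\Cov(F,\ph_x\mid\ph|_{B_R^-})]$ vanishes on $B_R^-$. It is at most $v$, because the conditional expectations of $F$ and $\ph_x$ are increasing functions of $\ph$. Outside $B_R^-$, the function $\omega_{B_R^+}$ is supported in the shell $\{R\le|x|<R+1\}$. Let $\sigma_R$ be its restriction to this shell, and let $\sigma=\sum_{R\geq R_0}\sigma_R$.

The shells are disjoint and a unit ball meets at most three of them, so $\|\sigma\|_*\le C$ by Theorem \ref{thm:harm}. By Proposition \ref{prop:mass}, $S_{s_0}\sigma\le C$. Lemmas \ref{lem:lip} and \ref{lem:SL} now give
\[
\sum_{R\geq R_0}\big(\Q_{B_R^+}-\Q_{B_R^-}\big)\le\int\sigma v\le\int(S_{s_0}\sigma)(f+s_0v)\le\frac C\delta .
\]
The summands decrease in $R$. Hence $\Q_B-\Q_{B_R^-}\le\Q_{B_R^+}-\Q_{B_R^-}\le C/(\delta R)$ at the field $h+\delta$.

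Next, couple $\ph\sim\nu_h$ and $\ph'\sim\nu_{h+\delta}$ so that $\ph\le\ph'$. For any set $B$, let $\Psi_B$ and $\Psi_B'$ be the two conditional expectations. By (C1), $\Psi_B\le\Psi_B'$, so
\[
\E|\Psi_B'-\Psi_B|=\E[F(\ph')-F(\ph)]\le\|f\|_1\big[m(h+\delta)-m(h)\big].
\]
Since $F$ is bounded, changing the field changes $\Q_B$ by at most $C[m(h+\delta)-m(h)]$, uniformly in $B$. This proves \eqref{eq:local}.

\emph{Step 4: Pure sequences.} By symmetry we may assume $h_n\geq0$. Let $K_R=K\cap\{|x|\le R\}$. The sets $(B_n)_R^-\cup N_n(K_R)$ are bounded and approximate $K_R$. By Step 2 and \eqref{eq:local},
\[
\limsup_n\Q_{B_n}\le\Q_{K_R}+C\limsup_n\big[m_n(h_n+\delta)-m_n(h_n)\big]+\frac C{\delta R}.
\]
Since $\Q_{K_R}\le\Q_K$, we obtain \eqref{eq:goal} by letting $R\to\infty$ and then $\delta\to0$. \qed

\subsection{Proof of Theorem \ref{thm:markov}}

Take a sequence converging to $\nu$ and couple it by Skorokhod's theorem.

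(i) Let $F\in\mathcal C$. By Theorem \ref{thm:conv}, $\Q_{N_n(K_j)}\to\Q_{K_j}$ for each $j$. Choose $j_n\to\infty$ so slowly that $\Q_{N_n(K_{j_n})}\to\lim_j\Q_{K_j}$. The sets $N_n(K_{j_n})$ approximate $K$, and they are bounded if the $K_j$ are compact. Hence $\lim_j\Q_{K_j}=\Q_K$. By backward martingale convergence, the projections of $F$ onto $L^2(\bigcap_j\F(K_j))$ and onto its subspace $L^2(\F(K))$ have the same norm, so they are equal. The claim follows by density.

(ii) Assume first that $K_1$ is compact. For $\delta>0$, let $K^\delta$ be the set of points of $K_2$ within distance $\delta$ of $K_1$. Let $K=K_2\cap\{|x|\le R\}$, with $R$ so large that $K^\delta\subset K$. Let $F\in\mathcal C$ have its test functions supported in the open $\delta/2$-neighbourhood of $K_1$.

Put $I_n=\Lambda_n\setminus N_n(K_2)$, and note that $I_n\subset K_1$. For large $n$, every neighbour of $I_n$, and every site on which $F_n$ depends, belongs to $I_n\cup N_n(K^\delta)$. By the nearest-neighbour Markov property, $\E[F_n\mid\ph_n|_{I_n^c}]$ is a function of $\ph_n|_{N_n(K^\delta)}$. Since $N_n(K^\delta)\subset N_n(K)\subset I_n^c$, we get $\Psi_{N_n(K)}=\Psi_{N_n(K^\delta)}$. Theorem \ref{thm:conv} yields
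\[
\E[F\mid\F(K)]=\E[F\mid\F(K^\delta)] .
\]
Letting $R\to\infty$, we may replace $K$ by $K_2$. By density the identity extends to every $F\in L^2(\F(K_1))$. Finally $K^\delta\downarrow K_1\cap K_2$ as $\delta\downarrow0$, so (i) gives
\[
\E[F\mid\F(K_2)]=\E[F\mid\F(K_1\cap K_2)].
\]
This is the required conditional independence, which is symmetric in $K_1$ and $K_2$.

Now let $\nu$ be pure and $K_1$ arbitrary. Let $D_n$ be the set of endpoints of the edges of $\Lambda_n$ that wrap around a non-compact direction of $M$. These sets escape to infinity. We repeat the argument with $K=K_2$, after removing $D_n$ from $I_n$ and adding it to $N_n(K_2)$ and $N_n(K^\delta)$. The enlarged sets still approximate $K_2$ and $K^\delta$, so Theorem \ref{thm:conv} applies. \qed

\section{Estimates on the harmonic measure}\label{sec:harm}

In this section we prove Theorem \ref{thm:harm}. A boundary lowers the variance of the field near it, while the counterterm stays fixed. This creates an attractive potential $U$, which is of order the inverse distance near a flat boundary. We show that $U$ is always small compared with the killing caused by the boundary. The following lemma does not use Proposition \ref{prop:apriori}.

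\begin{lemma}\label{lem:W}
After increasing $s_0$, the following hold for every $W\geq0$.
\begin{enumerate}
\item[(a)] For $s_0\le s\le\eps^{-2}$ and all $x$, we have $\int S_{W+s}(x,y)W(y)\,dy\le2$.
\item[(b)] For $s=s_0$, we have $S_sWS_{W+s}\one\le C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $S=S_{W+s}$ and $U(x)=S_s(0)-S(x,x)$. By (C3), $S\le S_s$ and $U\geq0$.

\emph{Step 1: Comparison with a random walk.} Let $j(x)=6\lambda^2S_s(x)^3$. Let $X$ be the random walk on $\Lambda$ with generator
\[
\mathcal L\xi(x)=\Delta\xi(x)+\int j(y)\big(\xi(x+y)-\xi(x)\big)dy .
\]
Put $\alpha=r+a_\eps+s+3\lambda S_s(0)-\int j$. By Proposition \ref{prop:mass} and the definition of $a_\eps$, we have $\alpha=s+O(\sqrt s)$. By \eqref{eq:ibp}, (C5) and $S\le S_s$,
\[
(\alpha-\mathcal L+W)S\le I+3\lambda US .
\]
The kernels $\Gamma=(\alpha-\mathcal L+W)^{-1}$ and $\Gamma_0=(\alpha-\mathcal L)^{-1}$ are symmetric and non-negative. Hence
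\begin{equation}\label{eq:resolvent}
S\le\Gamma+3\lambda\Gamma US,\qquad S\le\Gamma+3\lambda SU\Gamma,\qquad S_s\le\Gamma_0 ,
\end{equation}
where the last inequality is the case $W=0$. The kernel
\[
D=\Gamma_0-\Gamma=\Gamma W\Gamma_0=\Gamma_0W\Gamma
\]
is pointwise non-negative and also positive semidefinite. With $d(x)=D(x,x)$, we therefore have $D(x,y)\le\sqrt{d(x)d(y)}$. By \eqref{eq:SL} and \eqref{eq:resolvent}, $S_s-S\le SW\Gamma_0\le D+3\lambda SUD$. On the diagonal this gives
\begin{equation}\label{eq:U}
U\le d+3\lambda\sqrt d\,\big\|S(U\sqrt d)\big\|_\infty .
\end{equation}

\emph{Step 2: A bound on $d$.} Kill $X$ at rate $W(X_t)$. Let $\zeta$ be the killing time and $q_t(x)=\mathbb P_x(\zeta\le t)$. Let $p_t$ and $p_t^W$ be the heat kernels without and with killing. The Fourier symbol of $-\mathcal L$ dominates that of $-\Delta$, so $\|p_t\|_\infty\le C(1+t^{-3/2})$. Moreover,
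\[
(p_t-p_t^W)(x,x)=\int\big(p_{t/2}(x,y)^2-p^W_{t/2}(x,y)^2\big)dy\le2\|p_{t/2}\|_\infty\,q_t(x).
\]
Thus $d\le C\int_0^\infty e^{-\alpha t}(1+t^{-3/2})q_t\,dt$. By the Markov property of the killed walk,
\[
\Gamma\big(q_t^{5/3}\big)(x)\le\Gamma q_t(x)\le\E_x\int_0^\zeta\one_{\{\zeta\le t'+t\}}\,dt'\le t .
\]
Minkowski's inequality now gives
\[
\big(\Gamma(d^{5/3})\big)^{3/5}\le C\int_0^\infty e^{-\alpha t}(1+t^{-3/2})t^{3/5}dt\le C\alpha^{-1/10}.
\]
Let $\rho=(1+d)^{5/3}$. Since $\Gamma\one\le1/\alpha$, we can choose $s_0$ so large that
\begin{equation}\label{eq:kato}
12\lambda\|\Gamma\rho\|_\infty\le1\qquad\text{for every }W\geq0 .
\end{equation}

\emph{Step 3: A continuity argument.} Suppose that $U\le2(1+d)$. Then $3\lambda\|\Gamma U\|_\infty\le1/2$ by \eqref{eq:kato}. As in Khas'minskii's lemma, the first inequality in \eqref{eq:resolvent} gives
\begin{equation}\label{eq:khas}
\|S\xi\|_\infty\le2\|\Gamma\xi\|_\infty\qquad\text{for all }\xi\geq0 .
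\end{equation}
Since $U\sqrt d\le2\rho$, it follows from \eqref{eq:U} and \eqref{eq:kato} that $U\le d+\sqrt d\le\frac32(1+d)$.

Now replace $W$ by $tW$ with $t\in[0,1]$. The quantity $\max_xU/(1+d)$ is continuous in $t$ and vanishes at $t=0$. We have just shown that it never lies in $(3/2,2]$. So $U\le2(1+d)$ and \eqref{eq:khas} hold for every $W$. Applied to the function $W$, the kernel $\Gamma$ gives $1-\alpha\Gamma\one\le1$. This proves (a).

\emph{Step 4: Proof of (b).} By \eqref{eq:resolvent}, $S_sWS\le D+3\lambda DUS\le\Gamma_0+3\lambda\Gamma_0US$. Fix $z$ and put $\psi=\Gamma_0(z,\cdot)$. It suffices to bound $(\Gamma_0US\one)(z)=\int S(U\psi)$.

By \eqref{eq:kato} and \eqref{eq:khas}, $S(U^{5/3})\le C$. We apply H\"older's inequality twice, and use that $\int e^{|x|}S_s\le C$ for large $s_0$. This gives
\[
\int S(U\psi)\le C\int\big(S_s(\psi^{5/2})\big)^{2/5}\le C\Big(\int e^{|x-z|}S_s(\psi^{5/2})\Big)^{2/5}\le C\Big(\int e^{|x-z|}\psi^{5/2}\Big)^{2/5}.
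\]
By Proposition \ref{prop:mass}, $\int j(y)(e^{|y|}-1)dy\le C$. So $\E_0[e^{|X_t|}]\le Ce^{Ct}$, with $C$ independent of $s\geq s_0$. By Minkowski's inequality, the last display is at most
\[
C\int_0^\infty e^{-\alpha t}\|p_t\|_\infty^{3/5}\,\E_0[e^{|X_t|}]^{2/5}dt\le C\int_0^\infty e^{(C-\alpha)t}(1+t^{-9/10})\,dt .
\]
This is finite if $s_0$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:harm}]
Let $W=T\one_B$ and $s=s_0$. By \eqref{eq:SL} and Proposition \ref{prop:apriori},
\[
S_Wf\le S_{W+s}(f+sS_0f)\le CS_{W+s}\one .
\]
Hence $S_s(WS_Wf)\le C$ by Lemma \ref{lem:W}(b). For $x\in B$, \eqref{eq:ibp} reads
\[
TS_Wf(x)=f(x)+\Delta S_Wf(x)-(r+a_\eps)S_Wf(x)-\lambda\langle\ph_x^3\ph(f)\rangle_W .
\]
Let $T\to\infty$ with $\Lambda$ fixed. The last two terms vanish, so $WS_Wf\to\omega_B$ and $S_s\omega_B\le C$. By Proposition \ref{prop:mass} and \eqref{eq:green}, there exists $c>0$ such that $S_s(x)\geq c/|x|_\eps$ for $|x|\le c$. Covering a unit ball by boundedly many balls of radius $c$ gives $\|\omega_B\|_*\le C$.
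\end{proof}

\section{Convergence of noisy observations}\label{sec:noisy}

In this section we prove Theorem \ref{thm:noisy}. By \eqref{eq:bddpot} and Proposition \ref{prop:apriori}, there exists $\kappa>0$ such that $S_0\mu_n\le\kappa$ for all large $n$. Under any $\nu_{V,g}$, the covariance kernel lies between $0$ and $S_0$. By Schur's test, it has norm at most $\kappa$ as an operator on $\mathcal H_n$. We take $\tau=1/(2\kappa)$.

We argue by induction on $i$, the case $i=0$ being trivial. Assume the claim for $i$. By density, it implies that
\begin{equation}\label{eq:IH}
\E[X_n\mid\G_i^n]\to\E[X\mid\G_i]\quad\text{in }L^2
\end{equation}
whenever $X_n\to X$ in $L^2$ and $X$ is a function of $\ph$.

For $k\in\mathbb N$, let $P_k$ be the projection in $L^2(\mu)$ onto the functions that are constant on dyadic cubes of side $2^{-k}$. Let $q$ range over the finitely many such cubes with $\mu(q)>0$. For large $n$, knowing $P_ky^n_{i+1}$ is the same as knowing the vector
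\[
z_n^k=\bar\ph_n+\big(\sqrt\tau\beta_{i+1}(\one_q)\big)_q,\qquad\text{where }\bar\ph_n=\big(\tau\ph_n(\one_q\mu)\big)_q .
\]
Define $z^k$ and $\bar\ph$ in the same way from $\ph$.

\emph{Step 1: Removing the small scales.} Given $\G^n_i$, the field has some law $\nu_{V,g}$, and $y=y^n_{i+1}$ has density on $\mathcal H_n$ proportional to
\[
e^{-\|y\|^2/(2\tau)}\int e^{\langle y,\ph\rangle-\tau\|\ph\|^2/2}\,\nu_{V,g}(d\ph).
\]
The Hessian of the logarithm of the integral is the covariance operator of $\ph_n$ given $\G^n_{i+1}$. So minus the logarithm of the density has Hessian at least $1/\tau-\kappa=\kappa$. This remains true after conditioning on $P_ky$, which restricts the density to an affine subspace.

The gradient of $\E[F_n\mid\G^n_{i+1}]$ in $y$ is $u=\Cov(F_n,\ph_n(\cdot)\mid\G^n_{i+1})$. The Brascamp--Lieb inequality \cite{BL76} therefore gives
\[
\big\|\E[F_n\mid\G^n_{i+1}]-\E[F_n\mid\G_i^n,z_n^k]\big\|_2^2\le\kappa^{-1}\E\|(1-P_k)u\|^2_{L^2(\mu)} .
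\]
By \eqref{eq:subharm}, the right-hand side is at most $C\,\E\int\mu_n|u-u^s|+Cs4^{-k}$. By Lemma \ref{lem:reg}, we conclude that
\begin{equation}\label{eq:coarse}
\lim_{k\to\infty}\limsup_{n\to\infty}\big\|\E[F_n\mid\G^n_{i+1}]-\E[F_n\mid\G_i^n,z_n^k]\big\|_2=0 .
\end{equation}

\emph{Step 2: Finite-dimensional observations.} Fix $k$. Let $\pi$ be the Gaussian density of $(\sqrt\tau\beta_{i+1}(\one_q))_q$, which does not depend on $n$. By Bayes' formula, $\E[F_n\mid\G_i^n,z_n^k]=\Theta_n(z_n^k)$, where
\[
\Theta_n(z)=\frac{\E[F_n\,\pi(z-\bar\ph_n)\mid\G_i^n]}{\E[\pi(z-\bar\ph_n)\mid\G_i^n]} .
\]
In the same way $\E[F(\ph)\mid\G_i,z^k]=\Theta(z^k)$, where $\Theta$ can be taken continuous in $z$. Both $\Theta_n$ and $\Theta$ are bounded by $\|F\|_\infty$.

By \eqref{eq:trace}, $\bar\ph_n\to\bar\ph$ in probability. By \eqref{eq:IH}, $\Theta_n(z)\to\Theta(z)$ in probability for each $z$. The noise $\beta_{i+1}$ is independent of the fields and of $\beta_1,\dots,\beta_i$, so
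\[
\E|\Theta_n(z_n^k)-\Theta(z_n^k)|=\int\E\big[|\Theta_n(z)-\Theta(z)|\,\pi(z-\bar\ph_n)\big]dz .
\]
This tends to $0$, because $\pi$ is bounded and $(z_n^k)_n$ is tight. Also $\Theta(z_n^k)\to\Theta(z^k)$ in probability. Hence
\[
\E[F_n\mid\G_i^n,z_n^k]\to\E[F(\ph)\mid\G_i,z^k]\quad\text{in }L^2 .
\]
As $k\to\infty$, the right-hand side converges to $\E[F(\ph)\mid\G_{i+1}]$ by martingale convergence. Together with \eqref{eq:coarse}, this proves the claim for $i+1$. \qed

\section{The $\varphi^4_3$ Hamiltonian}\label{sec:ham}

\begin{proof}[Proof of Theorem \ref{thm:ham}]
We follow Nelson's argument \cite{N73a}. The measure $\nu$ inherits invariance under $\theta$ and under dyadic translations from the lattice. By continuity it is invariant under all translations. Thus $(T_t)$ is a unitary group on $L^2(\nu)$, and it is strongly continuous, as one checks on $\mathcal C$.

For $F\in\mathcal H$ and $t,t'\geq0$, Theorem \ref{thm:markov}(ii) gives
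\[
\E\big[T_{t+t'}F\mid\F((-\infty,t]\times\Sigma)\big]=\E\big[T_{t+t'}F\mid\F(\{t\}\times\Sigma)\big]=T_t\mathbf P_{t'}F .
\]
Applying $\E_0$ yields $\mathbf P_{t+t'}=\mathbf P_t\mathbf P_{t'}$. Clearly $\mathbf P_t$ preserves positivity and constants. The reflection $\theta$ acts as the identity on $\mathcal H$, so $\E_0\theta=\E_0$ and $\mathbf P_t^*=\E_0T_{-t}=\E_0\theta T_t\theta=\mathbf P_t$. Conditional independence of the two half-spaces gives $\E[(\theta F)F']=\E[\E_0F\,\E_0F']$.

Finally, suppose that $\mathbf HF=0$. Then $\|\E_0T_tF\|=\|F\|=\|T_tF\|$, so $T_tF=\E_0T_tF=F$ for all $t\geq0$. Hence $F$ is measurable with respect to $\bigcap_t\F([t,\infty)\times\Sigma)$. This $\sigma$-algebra is trivial by Theorem \ref{thm:markov}(i).
\end{proof}

\appendix

\section{The two-point function at large mass}\label{app:mass}

We prove Proposition \ref{prop:mass} by the method of \cite{BFS83b}, with an exponential weight. Rescale space by $\sqrt s$ and the field by $s^{-1/4}$. The new mesh, still written $\eps$, is at most $1$, and the new sides are at least $1$. Let $G$ now denote the unit mass Green function of the new torus. The new coupling is $\lambda'=\lambda/\sqrt s$, and the coefficient of $\frac12\ph^2$ is $1+r'-3\lambda'G(0)+6\lambda'^2\int G^3$. In the original variables,
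\[
sr'=r+a_\eps+3\lambda G_s(0)-6\lambda^2\int G_s^3=O(\sqrt s).
\]
Thus $\eta=\lambda'+|r'|=O(s^{-1/2})$.

Let $S$ be the rescaled two-point function and $E=S-G$. Let $w(x)=e^{\gamma|x|}$, with $\gamma$ so small that $G\le Cw^{-3}|x|_\eps^{-1}$ and $|\nabla G|\le Cw^{-3}|x|_\eps^{-2}$. Since $S_s(x)=\sqrt s\,S(\sqrt sx)$, it suffices to show that $N:=\|wE\|_\infty\le C\eta$.

Put $\psi=G^3-(\int G^3)\delta$. By \eqref{eq:ibp} and (C5),
\[
E=G*\Big[-\big(r'+3\lambda'E(0)\big)S+6\lambda'^2(S^3-G^3)*S+6\lambda'^2\psi*S-\mathcal R\Big].
\]
We have $S\le C(1+N)w^{-1}(1+|x|_\eps^{-1})$, and so $S^2*S^2\le C(1+N)^4w^{-1}(1+|x|_\eps^{-1})$. It follows that
\[
\|w(S^3-G^3)\|_1\le C(1+N)^3,\qquad\|wS\cdot(S^2*S^2)\|_1\le C(1+N)^5 .
\]
The weight $w$ is submultiplicative, so $\|w(G*S)\|_\infty\le\|wG\|_2^2+\|wG\|_1N\le C(1+N)$. These bounds control every term except the one containing $\psi$.

For that term, the bounds on $G$ and $\nabla G$ give $\|w^2(G(\cdot-y)-G)\|_2\le C|y|^{1/2}w(y)^2$. Since $\psi*G=\int G(y)^3(G(\cdot-y)-G)\,dy$, we obtain $\|w^2(\psi*G)\|_2\le C$. Hence
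\[
\|w(\psi*G*S)\|_\infty\le\|w(\psi*G)\|_2\|wG\|_2+\|w(\psi*G)\|_1N\le C(1+N).
\]
Altogether $N\le C\eta(1+N)^6$ when $\eta\le1$. The same bound holds with $(t\lambda',tr')$ in place of $(\lambda',r')$ for $t\in[0,1]$. Along this path $N$ is continuous, and it vanishes at $t=0$. For small $\eta$ it therefore cannot reach $1$, and so $N\le C\eta$. \qed

\section{A priori bounds}\label{app:apriori}

We prove Proposition \ref{prop:apriori}. Let $p_L(s,h)$ be the logarithm of the partition function of $\nu_{s,h}$ per unit volume, on the torus with sides $L=(L_1,L_2,L_3)$. We write $S^L$ for two-point functions on this torus, and use the index $1$ for the unit torus. Let $e(k)$ be the Fourier symbol of $-\Delta$.

\emph{Step 1: Comparison with the unit torus.} In each direction the transfer operator $\mathbf T$ is positive semidefinite, so $\operatorname{tr}\mathbf T^{L_i/\eps}\le(\operatorname{tr}\mathbf T^{1/\eps})^{L_i}$. Hence $p_L\le p_1$. By (C2) and (C6),
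\[
p_L(0,h)\le p_1(0,h)\le p_1(0,0)+Ch^2 .
\]

\emph{Step 2: The reverse comparison at zero field.} For fixed $\eps$, the difference $p_1(s,0)-p_L(s,0)$ tends to $0$ as $s\to\infty$. Therefore
\[
p_1(0,0)-p_L(0,0)=\frac12\int_0^\infty\big(S^1_s(0)-S_s^L(0)\big)ds .
\]
We show that this is at most $C$. The values of $G_1(0)$ on different tori differ by $O(1)$. For $s\le s_0$, the infrared bound and (C6) give $S_s^1(0)\le S_0^1(0)\le G_1(0)+C$. Proposition \ref{prop:mass} gives $S_s^L(0)\geq S^L_{s_0}(0)\geq G_1(0)-C$. So the integrand is bounded above on $[0,s_0]$.

For $s\geq s_0$, let $B$ be the set of sites of the unit torus with some coordinate equal to $1/2$, and let $W=T\one_B$. As $T\to\infty$, the model with potential $s+W$ becomes the Dirichlet model on the open unit cube. By (C3), $S_s^L(0)\geq\lim_TS^1_{s+W}(0,0)$. By \eqref{eq:SL},
\[
S^1_s(0)-S^1_{s+W}(0,0)\le\Big(\max_BS_s^1\Big)\int S^1_{s+W}(0,y)W(y)\,dy .
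\]
For $s\le\eps^{-2}$ this is at most $Ce^{-c\sqrt s}$, by Lemma \ref{lem:W}(a) and Proposition \ref{prop:mass}.

For $s\geq\eps^{-2}$ we have $r+a_\eps\geq-s/2$. So \eqref{eq:ibp} and (C3) give $S^1_{s+W}\le(s/2-\Delta+W)^{-1}$ and $S_s^1\le G_{s/2}$. The last display is then at most
\[
\max_BG_{s/2}\le2s^{-1}\eps^{-3}(1+s\eps^2/12)^{-1/(2\eps)},
\]
by the random walk expansion of $G_{s/2}$. The integral of this over $s\geq\eps^{-2}$ is bounded uniformly in $\eps$.

\emph{Step 3: Conclusion.} Since $p_L(0,\cdot)$ is even and convex, Steps 1 and 2 give
\[
0\le p_L(0,h)-p_L(0,0)\le C(1+h^2).
\]
The chessboard bound with $t=\pm1$ yields $\E_{\nu_h}[\ph(\one_{[0,1)^3})^2]\le C$. In particular $|m(h)|\le C$.

Let $\hat S\geq0$ be the Fourier transform of $x\mapsto\E_{\nu_h}[\ph_0\ph_x]$, and let $\int dk$ denote $(L_1L_2L_3)^{-1}\sum_k$. The Fourier transform of $\one_{[0,1)^3}$ is bounded below in modulus on $\{|k|\le1\}$. Thus
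\[
\int_{|k|\le1}\hat S\,dk\le C,\qquad\hat S(k)\le\frac1{e(k)}\quad\text{for }|k|>1,
\]
where the second inequality is the infrared bound. If $\xi$ is supported in a ball of radius $R$, then $|\hat\xi(k)|^2\le C_R\int\xi G_1\xi$ for $|k|\le1$. This follows by testing $\xi$ against $e^{ik\cdot x}$ times a smooth cutoff. The bound on $\E_{\nu_h}[\ph(\xi)^2]$ follows.

Finally take $h=0$. The last display shows that $\hat S\le\hat G_1+\hat b$ for some $\hat b\geq0$ with $\int\hat b\,dk\le C$. So the function $G_1+b-S_0$ is positive definite. Its value at $0$ is at most $C$, because $S_0(0)\geq S_{s_0}(0)\geq G_1(0)-C$. It is therefore bounded by $C$ in absolute value everywhere. Since $|b|\le C$, we conclude that $S_0\le G_1+C$. \qed

\end{document}
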